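\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathfrak c}
\newcommand{\Nd}{N_{\mathrm{dist}}}

\begin{document}
\title{On the number of distinct zeros of Selberg's zeta function associated to compact Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Selberg zeta function $Z_M$ of a compact hyperbolic Riemann surface $M$ has $\asymp T^2$ zeros on the critical line up to height $T$. Their orders are the multiplicities of the Laplace eigenvalues, and are conjectured to be bounded. The trace formula shows only that $\gg T\log T$ of the zeros are distinct. We prove that $\gg T^2$ of them are distinct for all but countably many $M$. For these surfaces a positive proportion of the spectrum has bounded multiplicity, and a positive proportion of the zeros of $Z_M'$ lie to the right of the critical line. The proof continues the Laplacian to quasi-Fuchsian groups and studies its resolvent near the edge of the spectrum by means of a zero estimate for Wronskians.
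\end{abstract}

\section{Introduction}

\subsection{Simple zeros of the Riemann zeta function}

Levinson and Montgomery \cite{LM} compared the zeros of the Riemann zeta function with those of its derivative. This comparison led to Levinson's theorem \cite{Le} that a third of the zeros are on the critical line. Heath-Brown \cite{HB} and Selberg observed that the zeros so found are simple.

\subsection{Selberg zeta functions and their derivatives}

Let $M$ be a compact hyperbolic Riemann surface. For $t>0$, the order of $Z_M$ at $1/2+it$ is the multiplicity of the eigenvalue $1/4+t^2$. By Weyl's law \cite{He,Be}, the number of these zeros with $t<T$ is
\begin{equation}\label{weyl}
\frac{\mathrm{vol}(M)}{4\pi}T^2+O(T/\log T).
\end{equation}
Let $\Nd(T;Z_M)$ count them without multiplicity. From \eqref{weyl}, each order is $O(T/\log T)$, and so
\begin{equation}\label{old}
\Nd(T;Z_M)\gg T\log T .
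\end{equation}
We are not aware of a published improvement of this order of magnitude, even for one surface. See \cite{Sa} for a discussion of the multiplicity problem.

Luo \cite{Lu} proved that $Z_M'$ has only finitely many non-trivial zeros with $\Re s<1/2$, and that its non-real zeros on the critical line are multiple zeros of $Z_M$. By his work and that of Garunk\v{s}tis \cite{Ga}, the non-trivial zeros $\rho'$ of $Z_M'$ satisfy
\begin{equation}\label{luo}
\sum_{0<\Im\rho'<T}1=\frac{\mathrm{vol}(M)}{4\pi}T^2+O(T),\qquad
\sum_{0<\Im\rho'<T}\Bigl(\Re\rho'-\frac12\Bigr)\sim\frac{T\log T}{2\pi}.
\end{equation}
Jorgenson and Smajlovi\'c \cite{JS} extended this theory to surfaces with cusps and to higher derivatives. They suggest that finer information on the zeros of $Z_M'$ might bear on the \emph{bounded multiplicities conjecture}, which says that the multiplicities are bounded in terms of $M$.

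The link is direct. Let $N^+(T;Z_M')$ count the zeros in \eqref{luo} with $\Re\rho'>1/2$. A zero of $Z_M$ of order $m$ is a zero of $Z_M'$ of order $m-1$, so
\begin{equation}\label{link}
N^+(T;Z_M')=\Nd(T;Z_M)+O(T).
\end{equation}
The known results leave both sides anywhere between $T\log T$ and $T^2$.

\subsection{The main result}

\begin{main}
For all but countably many compact hyperbolic Riemann surfaces $M$, there is a constant $c_M>0$ such that the following hold for all large $T$.

\noindent a) $\Nd(T;Z_M)\ge c_MT^2$.

\noindent b) At least $c_MT^2$ distinct eigenvalues below $1/4+T^2$ have multiplicity at most $1/c_M$.

\noindent c) $N^+(T;Z_M')\ge c_MT^2$.
\end{main}

\subsection{Remarks concerning the Main Theorem}

The order $T^2$ is best possible. Because the exceptional set is countable, the theorem applies inside every uncountable family of surfaces, however special. Such families include compact curves in moduli space, along which no degeneration is available. They also include loci of surfaces with a non-abelian symmetry group, on which the spectrum is never simple.

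We do not prove the bounded multiplicities conjecture. Part b) establishes it only for a positive proportion of the spectrum. The countable set is not identified, so the theorem says nothing about any one prescribed surface. Surfaces with cusps are not treated.

Uhlenbeck \cite{Uh} proved that a generic Riemannian metric has simple spectrum, using an infinite-dimensional space of perturbations. For hyperbolic metrics, the idea of following analytic eigenvalue branches comes from work on cusp forms by Phillips and Sarnak \cite{PS}, Wolpert \cite{Wo}, and Hillairet and Judge \cite{HJ}. We follow them into the complex domain, using the operators studied by Kim \cite{Ki}. Christiansen \cite{Ch} used subharmonicity in a parameter to count resonances. Section 3.3 is close in spirit to \cite{BLZ}. The counting of zeros by Wronskians is classical; see \cite{VP}. Section 6 combines Thurston's stretching problem \cite{Th}, the Ma\~n\'e lemma of ergodic optimization \cite{Bo}, the exchange argument of Aubry--Mather theory, and Cassaigne's count of special words \cite{Ca}.

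\subsection{Outline of the paper}

Section 2 contains background material. In Section 3 we suppose that a) fails for uncountably many surfaces. We obtain an analytic arc $M_\eps$ whose resolvent has $o(T^2)$ poles and growth $e^{o(T^2)}$, even for complex $\eps$.

For $\eps=i/N$ the lengths $\ell$ of closed geodesics are complex. The Euler factor $\prod_{j\ge0}(1-e^{-(s+j)\ell})$ has $\asymp T^2$ distinct zeros with $|s|\le T$. One expects the geodesic with the largest $\arg\ell$ to pass a positive proportion of them to the resolvent as poles. The difficulty is that the supremum of $\arg\ell$ need not be attained, so one must deal with a branching family of geodesics.

Sections 4 and 5 prove a zero estimate for functional equations on a finite graph. Section 6 shows that the nearly extremal geodesics are carried by a graph with boundedly many long edges. The proof is completed in Section 7, and Section 8 gives a corollary.

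\section{Background material}

\subsection{Basic notation}

We write $D_r=\{|z|<r\}$, and $n(f;E)$ for the number of zeros of $f$ in $E$, with multiplicity. The letters $C$ and $c$ denote large and small positive constants, which may change at each occurrence. We fix the genus and let $\mathcal T$ be Teichm\"uller space.

\subsection{Complex deformations}

Let $M_\eps$ be a real-analytic arc in $\mathcal T$, with $M_0=\Gamma\backslash\mathbb H$. In Bers coordinates it has the form $\sum t_j(\eps)\mu_j$. Here the $t_j$ are real analytic, and the $\mu_j$ form a real basis of harmonic Beltrami differentials, extended to the lower half-plane by reflection.

For small complex $\eps$, let $\mathsf f_\eps$ be the normalized quasiconformal map of the sphere with this coefficient. It is holomorphic in $\eps$, smooth off the real line, and within $O(|\eps|)$ of the identity \cite{AB}. Each $\gamma\in\Gamma$ deforms to the M\"obius map $\mathsf f_\eps\gamma\mathsf f_\eps^{-1}$, whose complex length we call $\ell_\gamma(\eps)$. For $p\in\mathbb H$ put $z=\mathsf f_\eps(p)$ and $z^*=\mathsf f_\eps(\bar p)$. The complex metric $-4\,dz\,dz^*/(z-z^*)^2$ descends to $M_0$. Its Laplacian $\Delta_\eps$ is holomorphic in $\eps$, and for real $\eps$ it is the non-negative Laplacian of $M_\eps$; see \cite{Ki}. The same construction works with several parameters.

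On $L^2(M_0)$ we have $\|(\Delta_\eps-\Delta_0)(\Delta_0+1)^{-1}\|\le C|\eps|$. So for $|\eps|\le\eps_0$ the resolvent $G(\lambda)=(\Delta_\eps-\lambda)^{-1}$ satisfies
\begin{equation}\label{sector}
\|G(\lambda)\|\le C/(1+|\lambda|)\quad\text{outside the sector }|\arg(\lambda+1)|<\pi/4 .
\end{equation}
By Weyl's inequality for singular values, $\Delta_\eps$ has $O(1+r)$ eigenvalues in $D_r$, uniformly in $\eps$.

A dot denotes $d/d\eps$ at $0$. From now on the arc has non-zero velocity at $0$. By \cite[Theorem 5.1]{Th}, $\dot\ell_\gamma$ then takes both signs on simple closed curves. Moreover $\dot\ell/\ell$ extends continuously to projective measured laminations \cite{Ke}.

\subsection{The Bowen--Series coding}

Let $\mathcal C$ be a chain of simple closed geodesics which cuts $M_0$ into the polygon of Adler and Flatto. We use the following results of \cite{BS,AF}; the arcs are listed explicitly in \cite[Section 2]{KU}. There are a finite alphabet, elements $\gamma_a\in\Gamma$, and disjoint closed arcs $I_a,J_a\subset\partial\mathbb H$ for each letter $a$. All their endpoints are endpoints of lifts of $\mathcal C$. They have these properties.

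\begin{itemize}
\item[(i)] The $I_a$ tile the circle, and $\gamma_aI_a$ is a union of arcs $I_b$. We then write $a\to b$. This relation is irreducible.
\item[(ii)] The arcs $\gamma_aJ_a$ with $a\to b$ tile $J_b$, and there are at least two of them.
\item[(iii)] The map $(x,y)\mapsto(\gamma_ax,\gamma_ay)$ of $\bigcup I_a\times J_a$ is conjugate, piecewise by elements of $\Gamma$, to the return map of the geodesic flow to $\mathcal C$. In particular, generic $\Gamma$-equivalent pairs lie on one orbit, and each closed geodesic outside $\mathcal C$ is represented by a periodic orbit.
\end{itemize}

These properties are topological, so $\mathcal C$ may be replaced by its image under a mapping class. Take a high power of a pseudo-Anosov class whose attracting lamination has $\dot\ell<0$. We may thus assume
\begin{equation}\label{shrink}
\dot\ell_\gamma<0\qquad(\gamma\in\mathcal C).
\end{equation}

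For each letter choose a real M\"obius chart in which $J_a=\{|y|\ge1\}$. Let $U_a$ be the $1$-neighborhood of $I_a$ in the Poincar\'e metric of $D_1$. A \emph{word} is a path $w=a_0\to\dots\to a_n$, with $|w|=n\ge0$. Words are concatenated along a common letter. Put $g_w=\gamma_{a_0}^{-1}\cdots\gamma_{a_{n-1}}^{-1}$, read in the charts.

By (ii), $g_w$ maps $D_1$ properly into itself when $n\ge1$. So it maps $\overline U_{a_n}$ into $U_{a_0}$ and uniformly contracts the Poincar\'e metric there. This persists for the deformed maps, also written $g_w$, if $\eps_0$ is small. We have
\[
g_w'(x)=e^{-\tau_w(x)}=\mathrm{const}\cdot(1-\eta_wx)^{-2},\qquad|\eta_w|\le1+O(|\eps|).
\]
Hence $\tau_w'=O(1)$ on $U_{a_n}$. Let $\ell(w)$ be the value of $\Re\tau_w$ at a fixed point of $I_{a_n}$. It is additive up to $O(1)$, and $c|w|-C\le\ell(w)\le C|w|$.

An infinite word $\omega=\omega_0\omega_1\dots$ determines the point $x_\omega=\bigcap_n g_{\omega_0\dots\omega_n}U_{\omega_n}$. Both $x_\omega$ and $\eta_w$ are bounded holomorphic functions of $\eps$, real for real $\eps$. The shift is denoted by $\sigma$.

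\subsection{Tolsa's theorem}

Every continuum $E\subset\mathbb C$ carries a positive measure $\nu$ of mass at least $c\operatorname{diam}E$ such that each disc of radius $r$ has mass at most $r$, and
\begin{equation}\label{tolsa}
\nu\Bigl\{z:\Bigl|\sum_{j=1}^n\frac1{z-z_j}\Bigr|\ge\lambda\Bigr\}\le\frac{Cn}\lambda
\end{equation}
for all $z_1,\dots,z_n$ and $\lambda>0$. The constants are absolute. This combines three facts: the analytic capacity of $E$ is at least $\frac14\operatorname{diam}E$; analytic capacity is comparable to the largest mass of a measure of linear growth with $L^2$-bounded Cauchy transform \cite{To1}; and $L^2$-boundedness implies the weak type estimate. See \cite[Chapters 2, 4 and 6]{To2}.

\section{Consequences of large multiplicities}

Call $M$ \emph{exceptional} if $\liminf\Nd(T;Z_M)/T^2=0$. Until the end of Section 7.4 we assume that $\mathcal T$ has uncountably many exceptional points.

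\subsection{An arc of exceptional surfaces}

\begin{lemma}\label{arc}
There are a real-analytic arc $M_\eps$ with non-zero velocity at $0$, and a sequence $T\to\infty$, along which
\[
\sum_\lambda T^2(\lambda+T^2)^{-2}\to0
\]
uniformly for real $\eps$ near $0$. The sum is over the distinct eigenvalues of $M_\eps$.
\end{lemma}

\begin{proof}
List the eigenvalues in increasing order with multiplicity. For a finite set $A$ of indices, let $\mathcal T_A$ be the set where $\lambda_i=\lambda_{i+1}$ for all $i\in A$. Each $\mathcal T_A$ has countably many isolated points. So some exceptional $M$ is isolated in no $\mathcal T_A$.

For an eigenvalue of $M$ of multiplicity $m$, let $\Pi$ be the continued spectral projection. The analytic germ $m\operatorname{tr}(\Delta^2\Pi)-(\operatorname{tr}\Delta\Pi)^2$ vanishes exactly where the eigenvalue does not split. The ring of germs is Noetherian, so finitely many of these germs generate the ideal of all of them. Near $M$, their common zero set agrees with some $\mathcal T_A$. By the curve selection lemma it contains a non-constant analytic arc $M_\eps$ through $M$, and all the germs vanish on this arc.

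By Rellich's theorem \cite{Ka}, the eigenvalues along the arc are analytic functions $\lambda(\eps)$ on a common interval, with $|\lambda'|\le C\lambda$. Two of them which agree at $0$ agree near $0$, hence everywhere.

Choose $\Lambda\to\infty$ so that $M$ has $\beta\Lambda$ distinct eigenvalues below $\Lambda$, with $\beta\to0$. Put $T^2=\beta^{1/2}\Lambda$. The branches starting below $\Lambda$ contribute at most $\beta^{1/2}$ to the sum. By Weyl's law the others contribute $O(\beta^{1/2})$. Finally, move the origin to a point of non-zero velocity.
\end{proof}

We apply Section 2 to this arc. The parameter $T$ always runs through this sequence.

\subsection{Growth of the resolvent}

\begin{proposition}\label{small}
Fix $|\eps|<\eps_0$. There are polynomials $\Xi(\lambda)=\prod_j\bigl((\lambda-\lambda_j)/T^2\bigr)$ of degree $o(T^2)$ such that $\Xi G$ is holomorphic and $|\Xi|+\|\Xi G\|\le e^{o(T^2)}$ for $|\lambda|\le100T^2$.
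\end{proposition}

\begin{proof}
The pairs $(\lambda,\eps)$ with $\lambda$ an eigenvalue of $\Delta_\eps$ form an analytic curve. Let $\lambda_j(\eps)$ be the points of its fibers, counted as roots of the local \emph{reduced} equations. They are distinct for all but countably many $\eps$. For the curve, or for one irreducible component, put
\[
\Phi(\eps)=\sum_jT^2|\lambda_j(\eps)+T^2|^{-2}.
\]
This is continuous, and bounded uniformly in $T$. For a polynomial $a$ and $\beta>0$, the locally finite sum $\sum_j(|e^{a(\eps)}|T^2|\lambda_j+T^2|^{-2}-\beta)^+$ is subharmonic. Letting $\beta\to0$ shows that $|e^a|\Phi$ is subharmonic for all $a$. Thus $\log\Phi$ is subharmonic.

It follows that each component has uncountably many points with $\eps$ real, since otherwise its $\Phi$ would vanish identically. At those points $G$ has simple poles, by self-adjointness. So $G$ has a pole of order one along each component, and its product with a local reduced equation is holomorphic.

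For the whole curve, Lemma \ref{arc} and the two-constants theorem give $\Phi(\eps)\to0$. Let $A\to\infty$ slowly enough, put $r=AT^2$, and form $\Xi$ from the $\lambda_j$ in $D_{4r}$. Then $\deg\Xi\cdot\log A=o(T^2)$. On $D_{4r}$ the function $\Xi G$ is holomorphic and $|\Xi|\le e^{o(T^2)}$.

Let $\Pi$ be the spectral projection of $\Delta_0$ for $[0,20r]$; it has rank $O(r)$. On $D_{10r}$ we have $\widetilde G=(\Delta_\eps+20r\Pi-\lambda)^{-1}=O(1/r)$. The function $d(\lambda)=\det(1-20r\widetilde G\Pi)$ therefore satisfies $|d|+\|dG\|\le e^{Cr}$. Also $1/d(-r)=\det(1+20rG(-r)\Pi)=O(e^{Cr})$. By the minimum modulus theorem, $\|G\|\le e^{Cr}$ on a circle of radius between $r$ and $2r$.

Apply the two-constants theorem in the part of the sector \eqref{sector} inside this circle. Seen from $|\lambda|\le100T^2$, the circular arc has harmonic measure $O(A^{-2})$. Hence $\log\|\Xi G\|\le o(T^2)+CT^2/A$.
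\end{proof}

\subsection{Continuation of a Poincar\'e series}

For letters $a,b$, and for $x\in U_b$, $|\eta|<1+c$ and large real $s$, put
\[
E_{ab}(s;\eta,x)=\sum_wg_w'(x)^s(1-\eta g_wx)^{-2s},
\]
the sum being over the words from $a$ to $b$.

\begin{proposition}\label{cont}
Let $\eps=i/N$ with $N$ large, and let $\alpha<\pi/2$. Then $E_{ab}$ continues meromorphically to $-\pi/3\le\arg s\le\alpha$, $|s|\ge C$. It is holomorphic in $\eta$ and $x$, and
\[
|E_{ab}|\le e^{C|s|}\bigl(1+\|G(s(1-s))\|\bigr).
\]
\end{proposition}

\begin{proof}
Let $L$ and $L'$ be the closed $1$-neighborhoods of the geodesics joining the endpoints of $I_a$ and of $J_b$. Let $\chi$ be a smooth function of the signed distance to the first geodesic. We take it supported in the half-plane facing $I_a$, and equal to $1$ there outside $L$. Define $\chi'$ in the same way from $J_b$. In the charts of $a$ and $b$ respectively, put
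\[
\mathsf P(p)=\frac{(z-z^*)/2i}{(1-\eta z)(1-\eta z^*)},\qquad
\mathsf P'(p)=\frac{(z-z^*)/2i}{(z-x)(z^*-x)}.
\]
With $\lambda=s(1-s)$, the functions $h=(\Delta_\eps-\lambda)(\chi\mathsf P^s)$ and $h'=(\Delta_\eps-\lambda)(\chi'\mathsf P'^s)$ are supported in $L$ and $L'$. Let $\tilde h,\tilde h'$ be their sums over $\Gamma$.

First take $\eps,\eta,x$ real and $s$ large. Unfolding gives
\[
\int_M(G\tilde h)\tilde h'=\sum_{\gamma\in\Gamma}t_\gamma,\qquad
t_\gamma=\int_{L'}(\chi\mathsf P^s)(\gamma p)\,h'(p).
\]
Call $\gamma$ \emph{marginal} if $\gamma L'$ meets $L$. For other $\gamma$, the function $\chi\circ\gamma$ is $0$ or $1$ on all of $L'$. Write $\chi'\mathsf P'^s$ as the free resolvent applied to $h'$, and let the point tend to $\gamma^{-1}(1/\eta)$. The boundary value of the free resolvent is $\kappa(s)=\Gamma(s)/(2\sqrt\pi\,\Gamma(s+\frac12))$ times the Poisson kernel to the power $s$. So for non-marginal $\gamma$,
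\[
\kappa(s)t_\gamma=
\begin{cases}\gamma'(x)^s(1-\eta\gamma x)^{-2s}&\text{if }\gamma(\partial\mathbb H\setminus J_b)\subset I_a,\\0&\text{otherwise.}\end{cases}
\]
In the first case $\gamma I_b\times J_a$ lies in both $I_a\times J_a$ and $\gamma(I_b\times J_b)$. By (iii), $\gamma=g_w$ for a unique word from $a$ to $b$. Conversely, if $g_w$ is not marginal, the arcs $g_w(\partial\mathbb H\setminus J_b)$ and $I_a$ are nested. The first is the smaller for all but finitely many $w$. Thus, apart from finitely many terms of the series,
\begin{equation}\label{green}
E_{ab}=\kappa(s)\int_M(G\tilde h)\tilde h'-\kappa(s)\sum_{\gamma\text{ marginal}}t_\gamma+\sum_{g_w\text{ marginal}}g_w'(x)^s(1-\eta g_wx)^{-2s}.
\end{equation}
For large real $s$ all terms are holomorphic in $\eps,\eta,x$, so \eqref{green} holds at $\eps=i/N$.

Fix $o\in\mathbb H$ and put $d=d(o,p)$. On the support of $\chi$, the function $\beta=-\log\mathsf P$ is holomorphic in $\eps$. It is $O(1+d)$, because $\mathsf f_\eps$ is bi-H\"older. For large $d$ it differs by a bounded function from the analytically continued distance. Hence
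\[
\beta=d+\eps\dot d+O(1+|\eps|^2d).
\]
Suppose $p$ is within bounded distance of $L$, or of $\gamma L'$ with $\gamma$ marginal. Each half of such a strip is asymptotic to a lift of $\mathcal C$. So the segment $[o,p]$ splits into at most three pieces, each within bounded distance of a lift of $\mathcal C$. The first variation formula and \eqref{shrink} give $\dot d\le C-cd$.

For large $N$ we get $\Re\beta\ge d/2-C$ and $-C-Cd/N\le\Im\beta\le C$. In the stated sector, therefore,
\[
|\mathsf P(p)^s|\le e^{C|s|-c|s|d}.
\]
The same bound holds for $h$ and $h'$. With $p=g_wo$, it also holds for the terms of the last sum in \eqref{green}. For large $|s|$ it is summable over any $\Gamma$-orbit. So $\tilde h$, $\tilde h'$ and both marginal sums are holomorphic and $O(e^{C|s|})$.
\end{proof}

\section{Preliminary lemmas}

In this section the number and the dimensions of the spaces considered are bounded, and constants depend only on that bound.

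Let $\|f\|_r$ be the $L^2$ mean of $f$ on $|z|=r$. For a space $V$ of holomorphic functions with a given basis, let $W(V)$ be the Wronskian and $\|V\|_r^2$ the Gram determinant. The \emph{doubling exponent}
\[
d_r(V)=\log(\|V\|_{2r}/\|V\|_r)
\]
does not depend on the basis. It is non-decreasing in $r$, because $\|V\|_r^2$ is a power series in $r$ with non-negative coefficients. Diagonalizing the two norms shows that $d_r(V)\asymp\max_{f\in V\setminus0}d_r(f)$.

Suppose $d_r(f)\le K$, where $K\ge1$. Jensen's formula and the Borel--Carath\'eodory inequality give, on $D_r$,
\begin{equation}\label{factor}
f(z)=\|f\|_r\,e^{\psi(z)}\prod_{j=1}^n\frac{z-z_j}r,\qquad n\le CK,\quad|\psi|\le CK,\quad z_j\in D_{3r/2}.
\end{equation}
We use three standard consequences. On each disc of radius $\varrho$ inside $D_{r/4}$, the doubling exponent is $O(K)$. The mean of $f$ on the boundary of that disc is at least $(\varrho/r)^{CK}\|f\|_r$. Finally, $|f|\ge e^{-CK}\|f\|_r$ on most circles $|z|=\varrho$ with $r/2\le\varrho\le r$.

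\begin{lemma}\label{vol}
Let $\dim V=P$ and $d_{8r}(V)\le K$, with $K\ge1$. Take a basis $f_j$ orthonormal for $\|\cdot\|_{16r}$, and put $W_j=r^{j(j-1)/2}W(f_1,\dots,f_j)$. Then $\|W_j\|_{15r}\le C$ and $\|W_j\|_r\ge e^{-CK}$. Consequently, for any basis, the mean of $\log|W(V)|$ on $|z|=r$ is
\[
\log\|V\|_r-\tfrac12P(P-1)\log r+O(K).
\]
\end{lemma}

\begin{proof}
Scale so that $r=1$. The upper bound is Cauchy's estimate. Assume the lower bound for $j<P$. Choose a circle of radius between $1/2$ and $3/4$ on which $|W_j|\ge e^{-CK}$ for all $j<P$. With $W_0=1$, the Frobenius factorization reads
\begin{equation}\label{frob}
\frac{W(f_1,\dots,f_{P-1},f)}{W_{P-1}}=(\partial-b_{P-1})\cdots(\partial-b_1)f,\qquad b_j=\Bigl(\log\frac{W_j}{W_{j-1}}\Bigr)'.
\end{equation}
Choose $f\in f_P+\langle f_1,\dots,f_{P-1}\rangle$ vanishing to order $P-1$ at a point of the circle. Integrating \eqref{frob} along the circle, one factor at a time, gives $|f|\le e^{CK}\|W_P\|_1$ there. But $\|f\|_{16}\ge1$, so $\|f\|_{1/2}\ge e^{-CK}$. This proves the lower bound. The last assertion follows from \eqref{factor}.
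\end{proof}

\begin{lemma}\label{curve}
Let spaces $V_i$ satisfy $d_{8r}(V_i)\le K$, with $K\ge1$. There is a Jordan curve around $0$ in $r<|z|<2r$ on which the following hold for each $V_i$. The Wronskians of Lemma \ref{vol} have modulus at least $e^{-CK}$. The monic operator $\partial^P+\sum a_j\partial^{P-j}$ with kernel $V_i$ satisfies $|a_j^{(l)}|\le C(K/r)^{j+l}$ for bounded $l$.
\end{lemma}

\begin{proof}
Take $r=1$. By Lemma \ref{vol}, each $W_j$ has the form \eqref{factor} on $D_4$. In view of \eqref{frob}, it suffices to have on the curve
\[
\Bigl|\sum_i\frac1{z-z_i}\Bigr|<AK,\qquad\sum_i\frac1{|z-z_i|^l}<(AK)^l\quad(l\ge2),\qquad\sum_i\log^+\frac1{|z-z_i|}<AK,
\]
for the zeros $z_i$ of each $W_j$. Here $A$ is a large constant.

If there is no such curve, the closed set where one of these inequalities fails contains a continuum crossing the annulus. Let $\nu$ be its measure from Section 2.4. The first inequality fails on a set of measure $O(1/A)$, by \eqref{tolsa}. So does the third, by Chebyshev's inequality and the growth bound on $\nu$. For the second, remove the discs of radius $1/(AK)$ about the $z_i$, which have total measure $O(1/A)$. The integral of the sum over the remainder is $O(K(AK)^{l-1})$, and Chebyshev's inequality applies again. Thus $\nu$ has mass $O(1/A)$, a contradiction.
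\end{proof}

\begin{lemma}\label{sum}
There is a constant $a$ with the following property. Let $S\ge2$, $k\ge1$, $R\ge S^a$ and $r\le R/32$. Let $\phi_i$ be holomorphic on $D_R$, with
\begin{equation}\label{freq}
|\phi_i'-\xi_i|\le1/R,\qquad|\xi_i|\le S,\qquad|\xi_i-\xi_j|\ge1/S\quad(i\ne j)
\end{equation}
for some constants $\xi_i$. Suppose $d_{8r}(V_i)\le K$ and $kr\ge S^aK$, with $K\ge1$. Then the sum $V=\sum e^{k\phi_i}V_i$ is direct, and
\begin{equation}\label{add}
n(W(V);D_r)\le\sum_in(W(V_i);D_{2r}).
\end{equation}
Moreover, for all $f_i\in e^{k\phi_i}V_i$,
\begin{equation}\label{turan}
\Bigl\|\sum_if_i\Bigr\|_{4r}\ge e^{-CSkr}\max_i\|f_i\|_{8r}.
\end{equation}
In particular $d_{4r}(V)\le CSkr$.
\end{lemma}

\begin{proof}
Let $P_i=\dim V_i$ and $P=\sum P_i$. Fix a point of the curve of Lemma \ref{curve}. Choose the basis $h_l$ of $V_i$ with $k^{-j}h_l^{(j)}=\delta_{jl}$ at that point, for $0\le j,l<P_i$. The differential equation gives $k^{-j}h_l^{(j)}=O(K/kr)$ for $P_i\le j<P$. Therefore
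\[
k^{-j}\partial^j(e^{k\phi_i}h_l)=e^{k\phi_i}\Bigl(\binom jl\xi_i^{j-l}+O(S^{C-a})\Bigr).
\]
The main terms form a confluent Vandermonde matrix. For large $a$, and for fixed bases of the $V_i$, we get along the curve
\[
W(V)=(1+\beta)\prod_ie^{kP_i\phi_i}W(V_i)\prod_{i<j}\bigl(k(\xi_j-\xi_i)\bigr)^{P_iP_j},\qquad|\beta|\le\tfrac12 .
\]
So the sum is direct, and the argument principle gives \eqref{add}.

For \eqref{turan} we may assume $\phi_i(0)=0$, so that $|e^{k\phi_i}|=e^{O(Skr)}$ on $D_{16r}$. Use the bases of Lemma \ref{vol}. Then $r^{P(P-1)/2}|W(V)|\ge e^{-CSkr}$ on the curve. By Cauchy's estimate $\|V\|_{4r}\ge e^{-CSkr}$. The map from coefficient vectors to $L^2(\partial D_{4r})$ has norm at most $e^{CSkr}$, and its singular values have product $\|V\|_{4r}$. So its least singular value is at least $e^{-CSkr}$.
\end{proof}

A zero of $f\in V$ of order $n$ is a zero of $W(V)$ of order at least $n-\dim V+1$. The next lemma extends this to tight clusters of zeros, with no further loss.

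\begin{lemma}\label{rolle}
There is a constant $C_0$ with the following property. Let $n\ge C_0$, $L\ge2$, $\dim V=P$ and $d_1(V)\le Ln$. Suppose some non-zero $f\in V$ has at least $n$ zeros in the disc of radius $L^{-C_0}$ about $0$. Then $n(W(V);D_1)\ge n-P+1$.
\end{lemma}

\begin{proof}
We may assume $P\ge2$ and $n(W(V);D_1)\le n$. For $r\le1/8$ and $A$ a power of $2$, Lemma \ref{vol} and Jensen's formula give
\begin{equation}\label{jensen}
\log\bigl(\|V\|_r/\|V\|_{r/A}\bigr)\le(n+P^2)\log A+C(1+d_{8r}(V)).
\end{equation}
The left side is at least $d_{r/A}(V)\log_2A$. For a large fixed $A$ and large $n$, it follows that $d_{r/A}(V)\le n+\frac12d_{8r}(V)$. After $O(\log L)$ iterations we reach a radius $r_1\ge L^{-C}$ with $d_{8r_1}(V)\le3n$.

Now let $A$ be a larger constant, and put $r_0=r_1/A^2$. Take $C_0$ large in terms of $A$. By \eqref{jensen},
\[
\log\bigl(\|V\|_{r_1}/\|V\|_{r_0}\bigr)\le2n\log A+Cn .
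\]
Write $f=ph$, where $p$ is monic of degree $n$ and has its zeros in $D_{r_0/2}$. Then
\[
\log\bigl(\|f\|_{r_1}/\|f\|_{r_0}\bigr)=2n\log A+\log\bigl(\|h\|_{r_1}/\|h\|_{r_0}\bigr)+O(n).
\]
Choose a basis of $V$ orthogonal for both norms. The logarithms of the ratios of the norms are non-negative, and their sum is at most $2n\log A+Cn$. The largest is at least the one for $f$, which is at least $2n\log A-Cn$. So the logarithmic ratio is $O(n)$ for $h$, and also for the span $V'$ of the other $P-1$ basis vectors. In particular $f\notin V'$.

Put $r=r_1/A$. By monotonicity, $d_{8r}(h)$ and $d_{8r}(V')$ are $O(n/\log A)$. Apply Lemma \ref{curve} to $\mathbb Ch$ and $V'$. Let $\mathcal D$ be the monic operator with kernel $V'$. On the curve,
\[
\frac{W(V)}{W(V')f}=\frac{\mathcal Df}f=\Bigl(\frac nz\Bigr)^{P-1}\Bigl(1+O\Bigl(\frac1{\log A}\Bigr)\Bigr).
\]
This has winding number $1-P$, which proves the lemma.
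\end{proof}

\section{A zero estimate}

Consider a strongly connected directed graph with at least one and at most $B$ edges, and a marked vertex $v_0$. For an edge $e$ leaving $v$, we write $v'$ for the vertex it enters. In this section constants depend only on $B$. We take $a$ from Lemma \ref{sum}, for spaces of dimension up to $(B+1)^{B+1}$. We assume that $S\ge C$ and $R\ge S^C$ for a sufficiently large $C$, and that the following hold.

\begin{itemize}
\item[(H1)] Each edge carries a M\"obius map $g_e:D_R\to D_{1/R}$ with $|g_e'|\ge e^{-S}$. Distinct edges entering the same vertex have disjoint images.
\item[(H2)] Each edge carries a holomorphic $\phi_e$ on $D_R$ with $10\le\Re\phi_e(0)\le S$. There is a \emph{source} $f_0=e^{k\phi_0}p$, where $p$ is a polynomial of degree at most $m$, possibly zero. The $\phi_e$ of the edges leaving any one vertex satisfy \eqref{freq}. At $v_0$ we include $\phi_0$ in this condition if $p\ne0$.
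\item[(H3)] The functions $F_v$ are holomorphic on $\overline D_4$. The largest of the $\|F_v\|_1$ and $\|f_0\|_1$ is $1$. On $D_4$,
\begin{equation}\label{system}
\Bigl|F_v-\sum_{e\text{ leaving }v}e^{k\phi_e}F_{v'}\circ g_e-\mathbf 1_{v=v_0}f_0\Bigr|\le e^{-kR}.
\end{equation}
\end{itemize}

\begin{proposition}\label{zero}
Put $K_0=kS^{-a-6}$ and $\rho=R^{-1/8}$. There is a constant $B_1$ such that the following hold when $k$ is large in terms of $R$ and $m$.

\noindent a) Each $F_v$ is non-zero and has at most $S^Ck$ zeros in $D_1$.

\noindent b) Some $F_v$ has more than $K_0$ zeros in $D_{1/R}$.

\noindent c) If $F_v$ has more than $K_0/2$ zeros in $D_\rho$, then it has at most $m+B_1$ zeros in $D_\rho\setminus D_{1/R}$.
\end{proposition}

The essential point is that the bound in c) does not depend on $k$.

\begin{proof}
The \emph{terms at $v$} are the functions $f_e=e^{k\phi_e}F_{v'}\circ g_e$, together with $f_0$ if $v=v_0$.

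\emph{Step 1: no $F_v$ is very small.} By \eqref{system}, $|F_v|\le e^{CSk}$ on $D_4$. Let $K\ge Sk$. By \eqref{factor}, if $\|F_{v'}\|_1\ge e^{-K}$ then $\|f_e\|_1\ge e^{-CSK}$. Also, if $\|f_e\|_1\ge e^{-K}$ then $d_1(F_{v'})\le CK$, and hence $d_{\sqrt R}(F_{v'}\circ g_e)\le CK$.

Suppose some term at $v$ has norm at least $e^{-S^Ck}$. By the pigeonhole principle there is $K\in[Sk,S^Ck]$ such that some terms have norm at least $e^{-K}$ and all others have norm at most $e^{-S^{a+3}K}$. Apply Lemma \ref{sum} to the large terms, with $r=CS^aK/k$. Their sum $f$ satisfies $d_{4r}(f)\le CS^{a+1}K$ and $\|f\|_{4r}\ge e^{-CS^{a+1}K}$. Hence $\|f\|_1\ge e^{-S^{a+2}K}$, and so $\|F_v\|_1\ge e^{-S^Ck}$.

Start from a function of norm $1$ and use strong connectivity. For all $v$ and $e$ we obtain
\begin{equation}\label{apriori}
\|F_v\|_1,\ \|f_e\|_1\ge e^{-S^Ck},\qquad d_1(F_v),\ d_{\sqrt R}(F_{v'}\circ g_e)\le S^Ck .
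\end{equation}
This proves a). It also makes the error in \eqref{system} negligible in what follows.

\emph{Step 2: light vertices.} Put $n_e=n(F_{v'};g_eD_R)$, and let $kS^{-C}\le K\le K_0$. Call $v$ \emph{$K$-light} if $n_e\le K$ for every edge leaving $v$. For such an edge, \eqref{factor} at radius $\sqrt R$ and \eqref{apriori} give
\[
d_1(F_{v'}\circ g_e)\le CK+S^Ck/\sqrt R\le CK .
\]
Apply Lemma \ref{sum} with $r=S^{a+1}K/k\le S^{-5}$. For $K$-light $v$ it gives
\begin{equation}\label{light}
d_{4r}(F_v)\le CS^{a+2}K,\qquad n(F_v;D_\rho)\le S^{a+3}K,\qquad\|F_v\|_{4r}\ge e^{-k}\|f_e\|_{4r}.
\end{equation}
Suppose $v'$ is also $K$-light. The first bound for $v'$, with (H1) and \eqref{factor}, gives $\|F_{v'}\circ g_e\|_{4r}\ge e^{-k}\|F_{v'}\|_{4r}$. Since $|e^{k\phi_e}|\ge e^{9k}$ on $D_{4r}$, we get $\|F_v\|_{4r}>\|F_{v'}\|_{4r}$. So \emph{there is no cycle of $K$-light vertices}. Taking $K=K_0$ proves b).

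\emph{Step 3: counting zeros.} By the pigeonhole principle, choose $K\in[kS^{-C},K_0S^{-a-4}]$ so that no $n_e$ lies in $(K,S^{a+3}K]$. Call a vertex \emph{light} if it is $K$-light, and \emph{heavy} otherwise. By \eqref{light}, an edge with $n_e>K$ enters a heavy vertex. Also, every vertex as in c) is heavy.

Define spaces
\[
V_v=\sum_{e\text{ leaving }v}e^{k\phi_e}\,\widetilde V_{v'}\circ g_e+\mathbf 1_{v=v_0}\mathbb Cf_0,\qquad
\widetilde V_v=\begin{cases}\mathbb CF_v&v\text{ heavy},\\V_v&v\text{ light}.\end{cases}
\]
By Step 2 the recursion terminates, and $\dim V_v\le(B+1)^{B+1}$. Apply Lemma \ref{sum} inductively, with radii $r=S^C$, starting from \eqref{apriori}. We get $d_1(V_v)\le S^Ck$ and
\begin{equation}\label{input}
n(W(V_v);D_1)\le\nu_v:=\sum_{e\text{ leaving }v}n(W(\widetilde V_{v'});g_eD_R)+m\mathbf 1_{v=v_0}.
\end{equation}

Repeated substitution in \eqref{system} shows that $F_v$ is within $e^{-kR/2}$ of some $f\in V_v$ on $D_4$. By Rouch\'e's theorem, on a suitable circle, $n(f;D_{2\rho})\ge n(F_v;D_\rho)$. Let $v$ be heavy. Then $\nu_v>K$, and we claim
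\begin{equation}\label{output}
n(F_v;D_\rho)\le\nu_v+\dim V_v .
\end{equation}
This is clear if the left side is at most $K$. Otherwise it follows from Lemma \ref{rolle}, with $L=S^C$, and \eqref{input}.

Add \eqref{output} over the heavy vertices and \eqref{input} over the light ones. The disjointness in (H1) gives
\[
\sum_vn(W(\widetilde V_v);D_\rho)\le\sum_v\nu_v+B_1\le\sum_vn(W(\widetilde V_v);D_{1/R})+m+B_1 .
\]
Since $W(\widetilde V_v)=F_v$ for heavy $v$, this proves c).
\end{proof}

\section{Geodesics of nearly maximal rotation}

From now on $\eps=i/N$, with $N$ a large integer. In this section constants do not depend on $N$.

\subsection{The cost function}

Let $\vartheta$ be the supremum of $\Im\ell_\gamma(\eps)/\Re\ell_\gamma(\eps)$ over the periodic words, and put $\zeta=\vartheta+i$. Then $\Re(\zeta\ell_\gamma)\ge0$. We have $\ell_\gamma(\eps)=\ell_\gamma(0)+\eps\dot\ell_\gamma+O(\ell_\gamma(0)/N^2)$, and some closed geodesic outside $\mathcal C$ has $\dot\ell>0$. So $\vartheta\asymp1/N$.

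Any word $w$ can be closed up to a periodic word $\gamma$ by adding boundedly many letters. The difference $\tau_w(x_\omega)-\ell_\gamma$ is a bounded holomorphic function of $\eps$, real for real $\eps$. Hence $\Re\zeta\tau_w(x_\omega)\ge-C/N$. For $x\in U_b$ put
\[
u(x)=\sup_w\bigl(-\Re\zeta\tau_w(x)\bigr),
\]
over all words ending in $b$. This function is uniformly Lipschitz, and $0\le u(x_\omega)\le C/N$. By the definition of $u$, the \emph{cost}
\[
\cost(\omega)=\Re\zeta\tau_{\omega_0\omega_1}(x_{\sigma\omega})+u(x_{\sigma\omega})-u(x_\omega)
\]
is non-negative. A weak limit of nearly extremal periodic orbits is an invariant probability measure with $\int\cost=0$.

We choose three parameters in turn.
\begin{itemize}
\item $n_0=C_1N$, so that $\vartheta\ell(w)\ge10$ whenever $|w|\ge n_0/2$.
\item $\delta=e^{-C_2N}$, so that $\delta\le e^{-N-\ell(w)}$ whenever $|w|\le n_0$.
\item $n_1=C_3N\ge n_0$, so that words with at least $n_1/2$ letters contract by a factor at most $\delta^2$.
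\end{itemize}
In particular, $\cost$ varies by at most $\delta$ once the first $n_1$ letters are fixed.

Form a graph whose vertices are the words of $n_1$ letters. Its edges are the words of $n_1+1$ letters which begin some $\omega$ with $\cost(\omega)\le\delta$. Call an edge \emph{recurrent} if it lies on a cycle. Let $Y$ be the set of two-sided sequences all of whose edges are recurrent, and $Y^+$ the set of their right halves. Each finite path of recurrent edges extends to an element of $Y$.

Number the strongly connected components by a function $H$, with $0\le H\le L=e^{CN}$, which increases along the non-recurrent edges. Put
\[
\delta'=\delta/2L,\qquad\tilde u(\omega)=u(x_\omega)+\delta'H(\omega),\qquad\tilde\cost=\cost+\delta'(H\circ\sigma-H).
\]
Then
\begin{equation}\label{barrier}
\begin{cases}\tilde\cost(\omega)=\cost(\omega)\in[0,2\delta]&\text{if $\omega$ begins with a recurrent edge,}\\
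\tilde\cost(\omega)\ge\delta'&\text{otherwise.}\end{cases}
\end{equation}
The invariant measure above has $\int\tilde\cost=0$. So $Y$ contains a sequence along which $\cost$ vanishes. For $w\omega\in Y^+$ with $|w|\le N^2$ we also have
\begin{equation}\label{rot}
\Im\tau_w(x_\omega)=\vartheta\ell(w)+O(1/N).
\end{equation}

\subsection{Separation and bounded branching}

Put $\mathrm d(\omega,\omega')=e^{-\ell(w)}$, where $w$ is the longest common initial word, and $\mathrm d=1$ if there is none. Up to a constant factor this is an ultrametric.

\begin{lemma}\label{sep}
a) If $\omega,\omega'\in Y^+$ have the same first letter, then $|x_\omega-x_{\omega'}|\asymp\mathrm d(\omega,\omega')$.

\noindent b) If $w$ occurs in $Y$ and $|w|\ge C$, then $|\eta_w-1|\ge c$.

\noindent c) Suppose two words $w,w'$ occurring in $Y$ share exactly their last $n\ge1$ letters, and each has at least $C$ more. Then $|\eta_w-\eta_{w'}|\ge e^{-Cn}$.

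\noindent For these words the same bounds hold at $\eps=0$.
\end{lemma}

\begin{proof}
Work first at $\eps=0$. By (i), an endpoint of $I_a$ has a unique forward code beginning with $a$. By (ii), an endpoint of $J_a$ has a unique backward code. These codes are eventually periodic, and their periods represent curves of $\mathcal C$. Such a period has $\Re\zeta\ell_\gamma(i/N)\ge c/N$, by \eqref{shrink}. By \eqref{rot}, it can be repeated only boundedly often in a word of $Y$.

So the points coded by $Y$ stay at distance at least $c$ from the endpoints of the $I_a$ and $J_a$. This gives b). By the tiling properties, it also gives a) and c) when only one letter is shared. These three bounds survive a perturbation of size $O(1/N)$. The general cases follow by applying the M\"obius map of the shared word.
\end{proof}

Let $\mathcal G$ be the graph whose vertices and edges are the words of $n_0$ and $n_0+1$ letters occurring in $Y$. Every edge lies on a cycle, so its components are strongly connected.

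\begin{lemma}\label{thin}
The graph $\mathcal G$ has $O(N)$ vertices, and $O(1)$ of them have more than one incoming or more than one outgoing edge. Each simple cycle of length at most $cN$ is an entire component. Consequently, for fixed $A$, only $O_A(1)$ paths of length $AN$ begin or end at a given vertex.
\end{lemma}

\begin{proof}
Suppose two elements of $Y$ share a word $w$ with $|w|\le n_0$, and differ both just before and just after it. Let $\omega,\omega'$ be their right halves starting with $w$, and put $x=x_\omega$, $x'=x_{\omega'}$. Let $\alpha,\alpha'$ be their preceding words of length $n_1$.

The first $n_1$ costs along $\alpha\omega$ and $\alpha'\omega'$ total at most $4n_1\delta$. Along the exchanged sequences $\alpha\omega'$ and $\alpha'\omega$ they are non-negative. On subtracting, the terms in $u$ cancel up to $O(\delta)$. Hence $\Re(\zeta X)\le CN\delta$, where
\begin{align*}
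X&=\tau_\alpha(x)+\tau_{\alpha'}(x')-\tau_\alpha(x')-\tau_{\alpha'}(x)\\
&=2\log\Bigl(1-\frac{(\eta_\alpha-\eta_{\alpha'})(x-x')}{(1-\eta_\alpha x')(1-\eta_{\alpha'}x)}\Bigr).
\end{align*}
Let $\varsigma$ be the sign of $(\eta_\alpha-\eta_{\alpha'})(x-x')$ at $\eps=0$. The tilings in (i) and (ii) order the successors and the predecessors of each letter. The sign $\varsigma$ records whether the two letters before $w$ and the two letters after $w$ are in the same order.

The function $-\varsigma Xe^{\tau_w}$ is bounded and holomorphic in $\eps$. By Lemma \ref{sep} it is at least $c$ at $\eps=0$. So its argument at $i/N$ is $O(1/N)$. Since $\arg\zeta=\pi/2+O(1/N)$, the choice of $\delta$ and \eqref{rot} give
\begin{equation}\label{twist}
\varsigma\sin(\vartheta\ell(w))\ge-C/N .
\end{equation}

Let $l(w)$ and $r(w)$ be the numbers of letters which precede and follow $w$ in $Y$. Suppose $|\sin\vartheta\ell(w)|>C/N$. Then \eqref{twist} determines $\varsigma$. The pairs of letters surrounding $w$ therefore form a monotone chain, with at most $l(w)+r(w)-1$ elements. Summing over the one-letter right extensions $wb$, we get
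\[
\sum_b(l(wb)-1)\le l(w)-1 .
\]
For the remaining $w$ this holds with a constant factor on the right. Those $w$ have $\ell(w)$ within $O(1)$ of a multiple of $\pi/\vartheta$. A word of length at most $n_0$ has only $O(1)$ such initial words. It follows that $\sum_{|w|=n}(l(w)-1)=O(1)$ for all $n\le n_0$. This sum is the increase in the number of words from length $n$ to length $n+1$, and it also equals $\sum_{|w|=n}(r(w)-1)$. This proves the first assertion.

Suppose a simple cycle of length $p\le cN$ is not a component. Then another edge enters it and another edge leaves it. So one element of $Y$ joins the periodic word and follows it for $n_0$ letters. A second follows it for $n_0$ letters and then leaves. Shift the second by multiples of $p$. We obtain overlaps $w$ as above, with $|w|$ running through a residue class modulo $p$ up to $n_0-O(p)$. The sign $\varsigma$ is the same for all of them. But for small $c$, the angle $\vartheta\ell(w)$ goes from below $1$ to at least $10$ in steps of at most $1/2$. This contradicts \eqref{twist}.

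Thus a path of length $cN$ meets each branching vertex at most once, and the last assertion follows.
\end{proof}

\subsection{A graph with long edges}

The components of $\mathcal G$ which are cycles correspond to finitely many periodic orbits in $Y$, of period $O(N)$. Call these orbits \emph{isolated}, and let $Y'$ be the rest of $Y$.

A \emph{fork} is a vertex of $\mathcal G$ with more than one incoming edge. Along a sequence in $Y'$, the gaps between consecutive forks are $O(N)$. They take boundedly many values, since a gap is determined by a fork and an incoming edge. After passing to a subsequence of $N$, each gap is either $o(N)$, and called \emph{short}, or at least $cN$, and called \emph{long}. By Lemma \ref{thin}, only boundedly many short gaps can occur in succession.

Let $\mathcal S$ be the set of right halves of elements of $Y'$ which begin at a fork followed by a long gap. Return times to $\mathcal S$ lie between $cN$ and $CN$. For $\omega\in\mathcal S$ there are boundedly many words $e$ such that $e\omega\in\mathcal S$ and $\omega$ is its first return. Each consists of a long gap followed by short gaps. So any two of them differ within their last $o(N)$ letters.

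Fix a large constant $A$. We require that $e^{-AN}\le\delta'$, and that $\mathrm d(\omega,\omega')\le e^{-AN}$ forces agreement in $n_1+CN$ letters, enough to decide membership in $\mathcal S$. By Lemma \ref{thin}, $\mathrm d$ takes boundedly many values above $e^{-2AN}$ on $\mathcal S\times\mathcal S$. So it omits an interval
\[
[\theta_1Q^{-3},\theta_1Q^3]\subset[e^{-2AN},e^{-AN}],\qquad Q=e^{cN}.
\]
The relation $\mathrm d<\theta_1Q^{-3}$ divides $\mathcal S$ into boundedly many classes $v$. Choose $\omega_v\in v$, and put $x_v=x_{\omega_v}$.

Each word $e$ attached as above to $\omega_v$ defines an edge from $v$ to the class $v'$ of $e\omega_v$. We obtain a graph with at most $B$ edges, where $B$ does not depend on $N$. Put
\[
\cost_e=\Re\zeta\tau_e(x_v)+u(x_v)-u(x_{v'}).
\]
Up to $O(\theta_1Q^{-3})$, this is the total cost along $e\omega$ for any $\omega\in v$. By the pigeonhole principle again, choose $\theta_0$ and $R=e^{cN}$ so that
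\[
[\theta_0R^{-3},\theta_0R^3]\subset[\theta_1/Q,\theta_1Q]
\]
contains no $\cost_e$, and $R^3\le e^{\ell(e)}$ for all $e$. Call $e$ \emph{free} if $|\cost_e|<\theta_0R^{-3}$. Every other edge has $\cost_e>\theta_0R^3$.

For each isolated orbit, add one vertex $v$, with $\omega_v$ a point of the orbit, and one loop given by a period. By a \emph{block} we mean such a vertex with its loop, or a strongly connected component of the graph of free edges. A block may be a single vertex without edges.

Recall that $\cost$ vanishes along some sequence in $Y$. If this sequence lies in $Y'$, its returns to $\mathcal S$ trace an infinite path of free edges. So one of the following holds.

\medskip
\noindent\textbf{Case I.} There is no cycle of free edges, and some isolated orbit has $\Re\zeta\ell_\gamma=0$.

\noindent\textbf{Case II.} There is a cycle of free edges.

\medskip
Let $v_0$ be the vertex of that orbit in Case I, and a vertex of that cycle in Case II.

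\section{Proof of the Main Theorem}

We fix a large $N$ in our subsequence and then let $T\to\infty$. We study the region
\[
\Omega=\{s=t(\zeta-\theta):\ T\le t\le2T,\ \theta_0R^{-1/4}\le\theta\le\theta_0\},\qquad k=t\theta .
\]
It has area $\gg_NT^2$, and $k\to\infty$ on it. It lies inside the sector of Proposition \ref{cont} with $\alpha=\pi/2-\vartheta/2$. In Sections 7.1 and 7.2 constants do not depend on $N$ unless so marked.

\subsection{A finite system of equations}

Let $w_0$ be an initial word of $\omega_{v_0}$ with $e^{-\ell(w_0)}\asymp\theta_1Q^{-2}$. The elements of $Y^+$ which begin with $w_0$ are exactly those of $v_0$. Put $\eta_0=1/\mathsf f_\eps(1)=1+O(1/N)$, in the chart of the first letter of $w_0$. For a polynomial $p$ of degree at most $m$, let
\[
f(\omega,x)=p(x)(1-\eta_0x)^{-2s-m}
\]
if $\omega$ begins with $w_0$, and $f(\omega,x)=0$ otherwise. Define
\[
F(\omega,x)=\sum_wg_w'(x)^sf(w\omega,g_wx),\qquad x\in U_{\omega_0}.
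\]
The terms with $|w|\ge|w_0|$ add up to a combination of $\eta$-derivatives of a series $E_{ab}$, taken at $1/\eta=g_{w_0}^{-1}(1/\eta_0)$. So $F$ has the continuation and the bound of Proposition \ref{cont}, with constants depending on $N$ and $m$. It satisfies
\begin{equation}\label{transfer}
F(\omega,x)=f(\omega,x)+\sum_{|w|=1}g_w'(x)^sF(w\omega,g_wx).
\end{equation}
It depends on $\omega$ only through the first letter and through which final segments of $w_0$ begin $\omega$. So $F(\omega,\cdot)=F(\omega_v,\cdot)$ when $\mathrm d(\omega,\omega_v)\le C\theta_1Q^{-3}$.

Let $s\in\Omega$ not be a pole, and let $p\ne0$. We rescale by setting
\begin{gather*}
F_v(z)=e^{-t\tilde u(\omega_v)}F(\omega_v,x_v+\theta z),\qquad
\hat g_e(z)=\frac{g_e(x_v+\theta z)-x_{v'}}\theta,\\
k\phi_e(z)=-s\tau_e(x_v+\theta z)+t\tilde u(\omega_{v'})-t\tilde u(\omega_v).
\end{gather*}
Let $f_0$ be obtained from $f$ as $F_{v_0}$ is from $F$. Note that $\Re\phi_e(0)=\ell(e)-\cost_e/\theta+O(1)$. For a block $\mathcal B$, let $\mathsf A_{\mathcal B}$ be the largest of the $\|F_v\|_1$ with $v\in\mathcal B$, including $\|f_0\|_1$ if $v_0\in\mathcal B$.

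\begin{lemma}\label{dom}
There is a block $\mathcal B$, depending on $s$, with $\mathsf A_{\mathcal B}>0$, such that for $v\in\mathcal B$ we have on $D_4$
\[
\Bigl|F_v-\sum_ee^{k\phi_e}F_{v'}\circ\hat g_e-\mathbf 1_{v=v_0}f_0\Bigr|\le e^{-kR}\mathsf A_{\mathcal B}.
\]
The sum is over the edges of $\mathcal B$ leaving $v$.
\end{lemma}

\begin{proof}
Let $\mathsf A=\max\mathsf A_{\mathcal B}$. Let $\mathsf A^*$ be the supremum of $e^{-t\tilde u(\omega)}|F(\omega,x)|$ over all infinite words $\omega$ and all $x$ within Poincar\'e distance $C\theta$ of $x_\omega$. This set of pairs is preserved by $(\omega,x)\mapsto(w\omega,g_wx)$. On it,
\[
|g_w'(x)^s|\,e^{t\tilde u(w\omega)-t\tilde u(\omega)}
=\exp\Bigl(-t\sum_{j<|w|}\tilde\cost(\sigma^jw\omega)+O(k|w|)\Bigr).
\]
We have $t\delta'\ge kR^3$. By \eqref{barrier}, a word of length $O(N)$ which introduces a non-recurrent step therefore has weight at most $e^{-kR^3+CNk}$.

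Iterate \eqref{transfer}. Stop a term when it first takes a non-recurrent step, or when $\mathrm d(w\omega,\omega_v)\le C\theta_1Q^{-3}$ and $|g_wx-x_v|\le\theta/2$ for some $v$. Every term stops within $CN$ steps, since return times are $O(N)$. There are at most $e^{CN}\le e^k$ terms. Those of the first kind contribute at most $\mathsf A^*/2$. The others, and the source terms, contribute at most $e^{CNk}\mathsf A$. Thus $\mathsf A^*\le e^{CNk}\mathsf A$.

Now iterate \eqref{transfer} from $\omega_v$. Stop at the first non-recurrent step or at the first return to a vertex. No source is met in between. This gives the stated equation, with the sum over all edges leaving $v$ and with error $e^{-kR^3/2}\mathsf A$. Edges between classes which are not free can be absorbed into this error.

Give the blocks integer heights $0\le h\le B$ which increase along free edges joining different blocks. Choose $\mathcal B$ to maximize $\mathsf A_{\mathcal B}e^{2kRh(\mathcal B)}$. Then $\mathsf A\le e^{2BkR}\mathsf A_{\mathcal B}$. A free edge leaving $\mathcal B$ contributes at most $e^{-2kR+CNk}\mathsf A_{\mathcal B}$. The lemma follows.
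\end{proof}

We call such a block \emph{dominant}. A block without edges does not contain $v_0$, so it cannot be dominant.

\subsection{The two kinds of dominant block}

\emph{Blocks of free edges.} After division by $\mathsf A_{\mathcal B}$, a dominant block of this kind satisfies (H1)--(H3) with some $S=e^{o(N)}$, as we now check. Since $R=e^{cN}$, Proposition \ref{zero} then applies when $N$ is large.

We have $\hat g_e(D_R)\subset D_{1/R}$, because $e^{-\ell(e)}\le R^{-3}$ and $|g_ex_v-x_{v'}|\le C\theta_1Q^{-3}$. Also $|\hat g_e'|\ge e^{-CN}$. Suppose the images of two edges entering the same vertex meet. Say $e$ leaves $v$ and $\tilde e$ leaves $\tilde v$, with $\ell(e)\le\ell(\tilde e)$. By Lemma \ref{sep} a),
\[
\mathrm d(e\omega_v,\tilde e\omega_{\tilde v})\le C\theta Re^{-\ell(e)}.
\]
So $\tilde e\omega_{\tilde v}=e\omega$ with $\mathrm d(\omega,\omega_v)\le C\theta R$. This forces $\omega\in v$. As both words are first returns, $\tilde e=e$ and $\tilde v=v$. This proves (H1).

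A free edge has $\Re\phi_e(0)\asymp N$. On $D_R$ we have $\phi_e'=\xi_e+O(\theta R)$, where
\[
\xi_e=2\zeta\eta_e/(1-\eta_ex_v).
\]
The source has the same form, with $\eta_0$ in place of $\eta_e$ and an extra error $O(m/t)$. By Lemma \ref{sep} b) and c), these numbers are $e^{-o(N)}$-separated at each vertex. This proves (H2), and (H3) is Lemma \ref{dom}.

\medskip
\emph{Isolated orbits.} Suppose the dominant block is an isolated orbit $\gamma$, with vertex $v$ and loop $e$. Put $q=e^{-\ell_\gamma}$. Let $\psi$ be the M\"obius map with $\psi(0)=x_v$, $\psi'(0)=1$ and $g_e\psi(y)=\psi(qy)$. Let $a_j$ and $b_j$ be the Taylor coefficients of $\psi'(y)^sF(\omega_v,\psi(y))$ and of $\psi'(y)^sf(\omega_v,\psi(y))$. By Lemma \ref{dom} and Cauchy's estimate,
\begin{equation}\label{coeff}
|(1-q^{s+j})a_j-b_j|\le(3\theta)^{-j}e^{-kR/2}\mathsf A',\qquad\mathsf A'=e^{t\tilde u(\omega_v)}\mathsf A_{\mathcal B}.
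\end{equation}
We have $|1-q^{s+j}|\ge c$ for all $j$ with at most one exception. Since $|q^{s+j}|\le|q|^{j-k}$, the exceptional $j$ is at most $k+1$.

Suppose $v\ne v_0$, so that all $b_j=0$. The exceptional $j$ must then exist. On $|y|\le2\theta$ the Taylor series equals $a_jy^j+O(e^{-kR/2}\mathsf A')$, and $|a_j|\theta^j\ge e^{-Ck}\mathsf A'$. Consequently
\begin{equation}\label{mono}
|1-q^{s+j}|\le e^{-k},\qquad F_v(z)\ne0\quad\text{for }1/R\le|z|\le1 .
\end{equation}

From here on, constants may depend on $N$.

\subsection{Case I}

Take $m=0$ and $p=1$, and let $q$ belong to the orbit $\gamma$ of $v_0$. Since $\zeta\ell_\gamma$ is purely imaginary, $1-q^{s+j}$ vanishes at the points $s=t\zeta-j$ with $t\in2\pi|\zeta\ell_\gamma|^{-1}\mathbb Z$. There are $\gg T^2$ such points in $\Omega$ at distance at least $1$ from its boundary. Surround them by disjoint circles of radius $\asymp1$. We choose the circles to stay at distance $\gg1$ from the corresponding lattices of all the isolated orbits.

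Consider one circle, with index $j=k+O(1)$. Suppose $F$ has no pole on or inside it. By \eqref{mono}, the dominant block at each point of the circle is that of $v_0$. By \eqref{coeff}, $\mathsf A'\le e^{Ck}|b_0|$, with $C$ independent of $N$.

The transformed source is $b_0(1-\eta'y)^{-2s}$. Here $|\eta'|$ is bounded below independently of $N$, by Lemma \ref{sep} b). So $|b_j|\theta^j\ge e^{-Ck}|b_0|$, again with $C$ independent of $N$. Now \eqref{coeff} gives
\[
a_j/b_j=(1+o(1))/(1-q^{s+j})
\]
on the circle. The left side has integral zero and the right side does not, which is impossible.

Hence $F$ has $\gg T^2$ poles in $\Omega$. By Propositions \ref{small} and \ref{cont}, they are zeros of $\Xi(s(1-s))$. This polynomial has degree $o(T^2)$, a contradiction.

\subsection{Case II}

Put $\varrho=\theta_0R^{-1/2}$ and $\mathcal A_v=\{\varrho\le|x-x_v|\le2\varrho\}$. For every $s\in\Omega$, this annulus corresponds to a subset of $D_\rho\setminus D_{1/R}$.

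For each vertex $v$ outside the block $\mathcal B_0$ of $v_0$, we require $F(\omega_v,\cdot)$ to vanish at $B_1+1$ fixed points of $\mathcal A_v$. Let $m$ be the total number of these conditions. They are linear in the $m+1$ coefficients of $p$. Cramer's rule gives a solution $p\not\equiv0$ whose coefficients are minors of the system. They are meromorphic in $s$ and do not depend on $T$. For this solution,
\begin{equation}\label{bound}
|F|\le e^{C|s|}\bigl(1+\|G(s(1-s))\|\bigr)^{m+1}.
\end{equation}

No block other than $\mathcal B_0$ can now be dominant. For an isolated orbit this follows from \eqref{mono}. For a block of free edges it follows from Proposition \ref{zero} b) and c), applied with zero source and with $0$ in place of $m$. So Proposition \ref{zero} applies to $\mathcal B_0$ for all $s\in\Omega$ outside a finite set.

\begin{lemma}\label{area}
For $v\in\mathcal B_0$, with $dA$ denoting area,
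\[
\int_{\mathcal A_v}\#\{s\in\Omega:F(\omega_v,x)=0\}\,dA(x)=o(T^2).
\]
\end{lemma}

\begin{proof}
Put $\Psi(s)=\int_{\mathcal A_v}\log|F(\omega_v,x)|\,dA(x)$. By Proposition \ref{zero} a), $\Psi\not\equiv-\infty$. In the sector $|\arg s|<\pi/3$, for large $|s|$, it is subharmonic and at most $C|s|$, by \eqref{sector} and \eqref{bound}.

Seen from a fixed point of that sector, the disc $|s-T|\le T/4$ has harmonic measure $\gg T^{-3/2}$. The two-constants theorem, applied to $\Psi-C\Re s$, shows that $\sup\Psi\ge-CT^{3/2}$ on this disc. By compactness of subharmonic functions and the maximum principle, $T^{-2}\Psi(Ts)\to0$ in $L^1_{\rm loc}$ of the sector.

By Proposition \ref{small}, $T^{-2}\log|\Xi(Ts(1-Ts))|\to0$ in $L^1(D_5)$. Define $\Psi_T$ like $\Psi$, with $\Xi^{m+1}F$ in place of $F$. Then $T^{-2}\Psi_T(Ts)$ is subharmonic and at most $o(1)$ on compact subsets of
\[
\{0<|s|<5,\ -\pi/3<\arg s<\pi/2-\vartheta/2\}.
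\]
It tends to zero on an open subset. By compactness and the maximum principle again, it tends to zero in $L^1_{\rm loc}$ of the whole domain. So the Riesz mass of $\Psi_T$ in $\Omega$ is $o(T^2)$. That mass bounds the integral in the lemma.
\end{proof}

Let $x_j(s)$ be the zeros of $F(\omega_v,\cdot)$ in $\mathcal A_v$. By the area formula and Lemma \ref{area},
\[
\int_\Omega\sum_j|x_j'(s)|^2\,dA(s)=o(T^2).
\]
So there is a horizontal segment $\Im s=t$ across $\Omega$ on which
\begin{equation}\label{line}
\int\sum_j|x_j'(s)|^2\,|ds|=o(T)\qquad\text{for every }v\in\mathcal B_0 .
\end{equation}
We choose it to avoid the excluded values of $s$ and the branch points of the zeros.

Let $n_v(s)$ count the zeros of $F(\omega_v,\cdot)$ with a fixed Lipschitz weight between $0$ and $1$. The weight is $1$ for $|x-x_v|\le\varrho$ and $0$ for $|x-x_v|\ge2\varrho$. Put $K_*=t\theta_0S^{-a-6}$, so that $K_*\gg T$.

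At the end $\theta=\theta_0$ of the segment, Proposition \ref{zero} b) gives a vertex with $n_v>K_*$. At the other end, part a) gives $n_v\le S^Ct\theta_0R^{-1/4}<K_*/2$, since the exponent $C$ depends only on $B$. Move from the first end until $n_v$ first equals $K_*/2$. Along the way, part c) shows that $\mathcal A_v$ contains at most $m+B_1$ zeros. By the Cauchy--Schwarz inequality and \eqref{line},
\[
\frac{K_*}2\le C\int\sum_j|x_j'|\,|ds|\le C\bigl((m+B_1)T\bigr)^{1/2}\,o(T^{1/2})=o(T).
\]
This is a contradiction.

\subsection{Completion of the proof}

Both cases are impossible. So $\mathcal T$ has only countably many exceptional points, in each genus. This proves a). By \eqref{weyl}, at most $C_MT^2/m$ distinct eigenvalues below $1/4+T^2$ have multiplicity greater than $m$. Taking $m$ large gives b), after decreasing $c_M$. Part c) follows from a) and \eqref{link}. \qed

\section{A corollary of the Main Theorem}

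The second formula in \eqref{luo} gives the total horizontal displacement of the zeros of $Z_M'$. It does not say how many zeros share it. With \eqref{old} alone, the zeros off the critical line might have mean distance $\gg1$ from it.

\begin{corollary}
For all but countably many $M$, the zeros of $Z_M'$ with $\Re s>1/2$ and $0<\Im s<T$ have mean distance $\asymp_M(\log T)/T$ from the critical line. If $\psi(T)\to\infty$, all but a proportion $o(1)$ of these zeros satisfy
\[
\frac12<\Re s<\frac12+\psi(T)\frac{\log T}T .
\]
\end{corollary}

\begin{proof}
By part c) and \eqref{luo}, there are $\asymp_MT^2$ such zeros, and their distances add up to $(1+o(1))T\log T/2\pi$. The second assertion follows from Markov's inequality.
\end{proof}

\end{document}
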